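\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{thm}
\newcommand{\newpara}{\medskip\noindent\refstepcounter{thm}{\bf(\thethm)\;}}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\tow}{\mathrm{tow}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fH}{\mathfrak H}
\newcommand{\cD}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}
\title{\textbf{Decomposition of the Diagonal for Complete Intersections of Small Codimension}}
\author{Claude}
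\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a very general complete intersection of dimension $n\ge 1$, cut out by $c$ equations of degree at least $2$ which are not all quadratic. We prove, in every characteristic, that no odd multiple of the diagonal of $X$ admits a decomposition once $c\ge 2\log^*n+C$. Here $\log^*$ is the iterated logarithm and $C$ is an absolute constant. In particular, $X$ is not retract rational and has no unirational parametrization of odd degree. For equations of degree at most $3$, the results of Nicaise--Ottem and Lange--Zhang require $c$ to grow linearly with $n$.
\end{abstract}

\medskip

\noindent{\bf MSC classification 2020:} 14E08, 14M10, 14C25, 19D45

\section{Introduction}

Let $k$ be an algebraically closed field and let $X$ be a smooth projective connected variety of dimension $n$ over $k$. Given a positive integer $N$, one says that $N\Delta_X$ \emph{admits a decomposition} if
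\[
N\Delta_X=\zeta\times X+Z\quad\text{in }\ \CH_n(X\times X)\,,
\]
where $\zeta$ is a zero-cycle and the support of $Z$ does not dominate the second factor. The least such $N$, or $\infty$ if there is none, is the \emph{torsion order} of $X$. It equals $1$ when $X$ is stably rational, retract rational or $\bA^1$-connected, and it divides the degree of every dominant rational map $\bP^n\dashrightarrow X$ (see e.g. \cite{CL17}, \cite{Sch21}, \cite{LS25}). Since the work of Voisin \cite{Voi15} and of Colliot-Th\'el\`ene and Pirutka \cite{CTP16}, its behavior under specialization has been one of the principal tools for the rationality problem.

Suppose that $X\subseteq\bP^{n+c}_k$ is a very general complete intersection of multidegree $(d_1,\dots,d_c)$. For hypersurfaces, Schreieder \cite{Sch19} excluded a decomposition of the diagonal when the degree is at least logarithmic in $n$. In characteristic $\ne 2$, the dependence on $n$ has recently been removed, by Hotchkiss \cite{Hot26} in degree $\ge5$ and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ26} in degree $4$. Liang and Xu \cite{LX26} have extended this to all characteristics and to all complete intersections with some $d_i\ge4$.

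Much less is known when all $d_i\le 3$. Nicaise and Ottem \cite{NO22} proved stable irrationality in several cases, among them fourfolds of type $(2,3)$ and fivefolds of type $(3,3)$. The best general result we know is due to Lange and Zhang \cite[Thm.\;1.2]{LZ25}: in characteristic $\ne2$ and dimension $\ge 4$, the torsion order is even if the Fano index $n+c+1-\sum d_i$ is $1$ or $2$. For quadrics and cubics this condition forces $n\le 2c+1$.

\medskip

In this paper we show that one cubic equation is enough to replace this linear bound on $n$ by a tower of exponentials. Put
\[
\tow(0)=1\,,\qquad \tow(j+1)=2^{\tow(j)}\,,
\]
and let $\log^*n$ be the least $j\ge 0$ with $n\le\tow(j)$.

\begin{thm}[See \ref{transfer} and \ref{end}]\label{main}
Let $k$ be an uncountable algebraically closed field of arbitrary characteristic. Let $X\subseteq\bP^{n+c}_k$ be a very general complete intersection of dimension $n\ge1$ and multidegree $(d_1,\dots,d_c)$, where all $d_i\ge2$ and some $d_i\ge3$. Assume that
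\[
c\ge 2\log^*n+8000\,.
\]
Then no odd multiple of $\Delta_X$ admits a decomposition. In particular:
\begin{enumerate}
\item $X$ is not stably rational, not retract rational and not $\bA^1$-connected.
\item Every dominant rational map $\bP^n\dashrightarrow X$ has even degree.
\end{enumerate}
\end{thm}

We deduce this from a statement about affine schemes.

\begin{thm}[See \ref{obstruction} and \ref{alldim}]\label{affine}
Let $n\ge1$ and $r\ge 2\log^*n+7841$. In every characteristic there exist an algebraically closed field $k$, a closed subscheme $V\subseteq\bA^{n+r+1}_k$ defined by $r$ polynomials of degree $\le2$ and one polynomial of degree $\le3$, a field extension $L/k$ and a point $P\in V(L)$ such that $V_L$ is smooth of dimension $n$ at $P$ and
\[
[P]\ne0\quad\text{in }\ \CH_0(V_L)/2\,.
\]
\end{thm}

We have not tried to optimize the additive constants. Our method falls short of a bound on $c$ independent of $n$, and it says nothing about cubic hypersurfaces or about intersections of quadrics alone.

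\medskip

The obstruction is carried by a quadric bundle over a torus, with equation $\sum_a z^ay_a^2+\cdots=0$, whose coefficients $z^a$ are monomials in distinct square classes. It is a variant of Schreieder's examples (\cite{Sch19}, \cite{Sch21}), which go back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO89}. We specialize zero-cycles in non-proper families, following \cite{LS25} and \cite{LZ25}. A quadric bundle of this kind is obtained in \cite{BBPZ26} from a quartic, by rescaling the normal directions to a Segre variety and matching each normal direction with a monomial coefficient. Our degenerations are of the same type.

The difficulty in degree $3$ is that the product of two quadratic relations, which is the building block in \cite{BBPZ26}, is no longer allowed. Each such product costs an additional quadratic equation. We overcome this in two steps. First, starting from $O(d^2)$ monomials, the cubic equation alone produces about $2^d$ monomials, and it can leave out a prescribed set of them (\S\,\ref{seccube}). Second, the square classes which were left out allow two quadratic equations to do the work of exponentially many (\S\,\ref{secamp}). Alternating these steps gives the tower.

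\medskip

\noindent{\bf Notation and conventions.} A characteristic is fixed throughout, and all fields have this characteristic. We write $\ov{F}$ for an algebraic closure of a field $F$, and $K^M_m(F)$ for its Milnor $K$-groups.

A complete intersection is \emph{very general} if the coefficients of its equations are algebraically independent over the prime field.

A \emph{lattice} $M$ is a free abelian group of finite rank. The split torus with character group $M$ is denoted by $T_M$, and $z^a$ is the character given by $a\in M$. Two elements of $M$ are \emph{congruent} if their difference lies in $2M$.

\section{Zero-cycles on affine complete intersections}

\newpara\label{defobs} Let $k$ be an algebraically closed field. By a \emph{system} over $k$ we mean a list of regular functions $F_1,\dots,F_c$ on the product $W$ of a split torus and an affine space. Its \emph{expected dimension} is $n=\dim W-c$. Let $V\subseteq W$ be the scheme of zeros. A point $P\in V(L)$, for a field extension $L/k$, is \emph{nonsingular} if the Jacobian matrix has rank $c$ at $P$. Equivalently, $V_L$ is smooth of dimension $n$ at $P$.

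We call the system \emph{obstructed} if there are a field extension $L/k$ and a nonsingular point $P\in V(L)$ whose class in $\CH_0(V_L)/2$ is nonzero. This property depends only on the $k$-scheme $V$ and the integer $n$.

\medskip

The next lemma is a version of \cite[Lemma\;3.8]{LS25} which needs no assumption on the fibers away from $P$.

\begin{lemma}\label{lift}
Let $F_1,\dots,F_c$ be regular functions on $W\times_k k[[\tau]]$. If their reductions modulo $\tau$ form an obstructed system over $k$, then $F_1,\dots,F_c$ form an obstructed system over $K=\ov{k((\tau))}$.
\end{lemma}
\begin{proof}
Let $\mathcal V$ be the scheme of zeros over $k[[\tau]]$ and $V$ its special fiber. Take $L$ and $P\in V(L)$ as in \eqref{defobs}. By Hensel's lemma, $P$ lifts to a point of $\mathcal V(L[[\tau]])$, whose generic point $\tilde P$ is nonsingular. Let $L'$ be the compositum of $K$ and $L((\tau))$ in $\ov{L((\tau))}$. We claim that $[\tilde P]\ne0$ in $\CH_0(\mathcal V_{L'})/2$.

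Otherwise this class already vanishes over the compositum $L_1$ of $L((\tau))$ with a finite extension $K_1$ of $k((\tau))$. As $k$ is algebraically closed, $K_1$ is generated by a root $\pi$ of an Eisenstein polynomial over $k[[\tau]]$. This polynomial is still Eisenstein over $L[[\tau]]$. Hence $R=L[[\tau]][\pi]$ is a discrete valuation ring with fraction field $L_1$ and residue field $L$. The specialization homomorphism
\[
\CH_0(\mathcal V_{L_1})\longrightarrow\CH_0(V_L)
\]
of \cite[\S\,20.3]{Ful98} requires neither properness nor flatness. It sends $[\tilde P]$ to $[P]$, because the closure of $\tilde P$ in $\mathcal V_R$ is a section passing through $P$. This contradicts the choice of $P$.
\end{proof}

\begin{prop}\label{transfer}
Let $n\ge1$. Suppose that, over some algebraically closed field, there is an obstructed system of polynomials $F_1,\dots,F_c$ on $\bA^{n+c}$ with $\deg F_i\le d_i$. Let $X\subseteq\bP^{n+c}_k$ be a very general complete intersection of multidegree $(d_1,\dots,d_c)$.

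Then no odd multiple of $\Delta_X$ admits a decomposition.
\end{prop}
\begin{proof}
Let $\Omega\subseteq k$ be the algebraic closure of the field generated by the coefficients of the equations of $X$. Then $X$ comes from a smooth connected complete intersection $Y$ over $\Omega$. Put $U=Y\cap\bA^{n+c}$.

Let $k_1$ be the field of the given system. Since $k_1((\tau))$ has infinite transcendence degree over $k_1$, we may choose polynomials $H_i$ of degree $d_i$ over $k_1[[\tau]]$ whose coefficients are algebraically independent over $k_1(\tau)$. The coefficients of the polynomials $F_i+\tau H_i$ are then algebraically independent over the prime field. So these polynomials define the base change of $U$ along an embedding $\Omega\to\ov{k_1((\tau))}$. By Lemma\;\ref{lift}, there are an extension $L/\Omega$ and a point $P\in U(L)$ with $[P]\ne0$ in $\CH_0(U_L)/2$.

Suppose that $N\Delta_X$ admits a decomposition. Spreading it out over a smooth $\Omega$-variety and restricting to a closed point, we obtain a decomposition of $N\Delta_Y$. Its action shows that $N$ kills the classes of degree zero in $\CH_0(Y_L)$. Choose an $\Omega$-point $P_\infty$ of $Y\setminus U$. Then $N([P]-[P_\infty])=0$ on $Y_L$, so $N[P]=0$ on $U_L$. Therefore $N$ is even.
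\end{proof}

\section{Frames and their cost}

We shall pass through a long sequence of degenerations. The following notion records what remains of the equations at each stage.

\newpara\label{defframe} A \emph{frame} is a triple $\fF=(M,S,A)$, where $M$ is a lattice, $S\subseteq M$ is a finite subset containing $0$, and $A\subseteq M$ is a finite set of pairwise incongruent elements. We put
\[
\dim\fF=\rk\,M+|A|\,.
\]
For a finite list $x$ of additional variables, let $\Lambda_j(S,x)$ be the space of functions which can be written as polynomials of degree $\le j$ in the variables $x$ and the characters $z^s$, $s\in S$. Thus the elements of $S$ are the exponents of those monomials which we are allowed to treat as linear forms.

An \emph{$r$-system on $\fF$} is a system of the shape
\begin{equation}\label{system}
\ell_1=\dots=\ell_b=0\,,\qquad q_1=\dots=q_r=0\,,\qquad \sum_{a\in A}z^ay_a^2+g=0
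\end{equation}
in the unknowns $z\in T_M$, $(y_a)_{a\in A}$ and $x$, where
\[
\ell_i\in\Lambda_1(S,x)\,,\qquad q_i\in\Lambda_2(S,x)\,,\qquad g\in\Lambda_3(S,x)\,.
\]
The list $x$, the number $b$ and the algebraically closed ground field are arbitrary. On the \emph{trivial frame} $(0,\{0\},\emptyset)$, an $r$-system consists of some polynomials of degree $\le1$, $r$ polynomials of degree $\le2$ and one polynomial of degree $\le3$ on an affine space.

We say that $\fF$ has \emph{cost} $\le\rho$ if the following holds for all $r$ and $n$: whenever there is an obstructed $r$-system of expected dimension $n$ on $\fF$, there is an obstructed $(r+\rho)$-system of expected dimension $n$ on the trivial frame. An $r$-system can be turned into an $(r+1)$-system by adding a variable $w$ and the equation $w=0$. So cost $\le\rho$ implies cost $\le\rho+1$.

\begin{lemma}\label{elementary}
Let $(M,S,A)$ be a frame of cost $\le\rho$.
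\begin{enumerate}
\item If $0\in S'\subseteq S$, then $(M,S',A)$ has cost $\le\rho$.
\item The frame $(M\oplus\Z u,\,S\cup\{u\},\,A)$ has cost $\le\rho$.
\item If $t=s+s'$ or $t=s-s'$ with $s,s'\in S$, then $(M,\,S\cup\{t\},\,A)$ has cost $\le\rho+1$.
\item Suppose $M=M_0\oplus\Z u$ with $u\in S$ and $A\subseteq M_0$. Let $s\in S\cap M_0$, and let $\pi:M\to M_0$ be the retraction with $\pi(u)=s$. Then $(M_0,\,\pi(S),\,A)$ has cost $\le\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case we start with an obstructed system on the new frame, and produce an obstructed system of the same expected dimension on $(M,S,A)$.

(1) The same system will do.

(2) Replace $z^u$ by a new variable $w$. The original scheme is the open subscheme $w\neq0$ of the resulting one, and a zero-cycle class is nonzero modulo $2$ if its restriction to an open subscheme is.

(3) Replace $z^t$ by a new variable $w$, and add the quadratic equation $w=z^sz^{s'}$ or $z^{s'}w=z^s$. The scheme of zeros is unchanged.

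(4) Lift each element of $\pi(S)$ to $S$, and add the linear equation $z^u=z^s$. Again the scheme of zeros is unchanged.
\end{proof}

We refer to the operations (2), (3) and (4) as \emph{adjoining a free generator}, \emph{adjoining a product} and \emph{substituting $s$ for $u$}. The only operation which enlarges $A$ is the following one.

\begin{prop}\label{squares}
Let $(M,S,A)$ be a frame of cost $\le\rho$. Let $t_1,\dots,t_\nu\in M$, and let $a_1,\dots,a_\nu\in M$ be incongruent to each other and to all elements of $A$. Suppose that
\begin{equation}\label{identity}
\sum_{i=1}^\nu z^{a_i}(w_i-z^{t_i})^2=g_0+QQ'
\end{equation}
with $g_0\in\Lambda_3(S,w)$ and $Q,Q'\in\Lambda_2(S,w)$, where $w=(w_1,\dots,w_\nu)$ are variables and the coefficients lie in the prime field.

Then the frame $(M,\,S\cup\{t_1,\dots,t_\nu\},\,A\cup\{a_1,\dots,a_\nu\})$ has cost $\le\rho+1$. If $Q=0$, it has cost $\le\rho$.
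\end{prop}
\begin{proof}
Consider an obstructed $r$-system on the new frame, over a field $k$, with $\ell_i,q_i,g$ as in \eqref{system}. Write these functions as polynomials of the allowed degrees in $x$, the $z^s$ with $s\in S$, and the $z^{t_i}$. Replacing $z^{t_i}$ by $w_i$ in these expressions gives functions $\tilde\ell_i,\tilde q_i,\tilde g$. Over $\ov{k((\tau))}$, the equations
\begin{equation}\label{deformed}
\begin{gathered}
\tilde\ell_1=\dots=\tilde\ell_b=0\,,\qquad \tilde q_1=\dots=\tilde q_r=0\,,\qquad w_0-Q=0\,,\\
\sum_{a\in A}z^ay_a^2+\tau^{-2}(g_0+w_0Q')+\tilde g=0
\end{gathered}
\end{equation}
form an $(r+1)$-system on $(M,S,A)$, with additional variables $x,w_0,\dots,w_\nu$. Its expected dimension is that of the given system.

Eliminate $w_0$, and make the change of variables $w_i=z^{t_i}+\tau y_{a_i}$. By \eqref{identity}, the last equation becomes
\[
\sum_{a\in A}z^ay_a^2+\sum_{i=1}^\nu z^{a_i}y_{a_i}^2+\tilde g=0\,.
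\]
All the equations now have coefficients in $k[\tau]$, and modulo $\tau$ they reduce to the given system. So \eqref{deformed} is obstructed by Lemma\;\ref{lift}. If $Q=0$, we omit the variable $w_0$ and its equation.
\end{proof}

\begin{coro}\label{onesquare}
Let $(M,S,A)$ be a frame of cost $\le\rho$. Let $a\in S$ be incongruent to all elements of $A$, and let $t\in M$ satisfy
\[
a+t\in S+S\,,\qquad a+2t\in S+S+S\,.
\]
Then $(M,\,S\cup\{t\},\,A\cup\{a\})$ has cost $\le\rho$.
\end{coro}
\begin{proof}
We have $z^a(w-z^t)^2=z^aw^2-2z^{a+t}w+z^{a+2t}\in\Lambda_3(S,w)$.
\end{proof}

In this situation we say that $t$ is \emph{adjoined by means of $a$}. The case where $t$ already lies in $S$ is allowed.

\section{Monomials indexed by a cube}\label{seccube}

Each application of Cor.\;\ref{onesquare} uses up one congruence class, and it may supply a new one. We show that this process can be kept going through a whole cube.

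\newpara\label{cubesetup} Let $M$ be a lattice and $d\ge4$. Let $b_0,b_1,\dots,b_d\in M$, where $b_1,\dots,b_d$ are linearly independent in $M/2M$. For $I\subseteq\{1,\dots,d\}$ put
\[
[I]=b_0+\sum_{i\in I}b_i\,.
\]
These $2^d$ elements are pairwise incongruent. We also fix a collection $\cD$, possibly empty, of subsets $D\subseteq\{1,\dots,d\}$ satisfying
\begin{equation}\label{pattern}
D\cap\{1,2,3,4\}=\{1,2,3\}\,.
\end{equation}
The vertices indexed by $\cD$ are the ones to be left out.

\begin{prop}\label{cube}
With notation as in $\eqref{cubesetup}$, let $(M,S,A)$ be a frame. Assume that $[I]\in S$ whenever $|I|\le2$, and that no $[I]$ with $I\notin\cD$ is congruent to an element of $A$.

Then the elements $[I]$ with $|I|\ge3$ and $I\notin\cD$ can be adjoined one after another, each by means of an element $[J]$ with $J\notin\cD$.
\end{prop}
\begin{proof}
We treat the sets $I$ in increasing order of $\sum_{i\in I}2^i$. When we come to $I$, call a set \emph{available} if it precedes $I$ and is not in $\cD$. The vertex indexed by an available set belongs to the current $S$. We must choose an available $J$ for each $I$, in such a way that the two conditions of Cor.\;\ref{onesquare} hold and $I\mapsto J$ is injective.

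Let $i_1<i_2<i_3$ be the three smallest elements of $I$, and let $\sigma(I)$ be the symmetric difference of $I$ and $\{1,\dots,i_3\}$. Then $i_1,i_2,i_3$ are the three smallest elements of the complement of $\sigma(I)$. Hence $\sigma$ is injective on the sets with at least three elements. For any $J\subseteq\sigma(I)$ we have
\begin{equation}\label{cubeid}
\begin{split}
[J]+[I]&=[I\setminus\{i_1,i_2\}]+[J\cup\{i_1,i_2\}]\,,\\
[J]+2[I]&=[I\setminus\{i_1\}]+[I\setminus\{i_2\}]+[J\cup\{i_1,i_2\}]\,.
\end{split}
\end{equation}
The three proper subsets of $I$ which occur here are available, since none of them contains $\{1,2\}$. The sets $J$ and $J\cup\{i_1,i_2\}$ precede $I$, since they are contained in
\[
I'=\{1,\dots,i_3-1\}\cup\{i\in I\mid i>i_3\}=\sigma(I)\cup\{i_1,i_2\}\,.
\]
So we may and do take $J=\sigma(I)$, unless $I'$ or $\sigma(I)$ is a member $D$ of $\cD$. In these two cases, write $D=\{1,2,3\}\cup H$ with $H\subseteq\{5,\dots,d\}$.

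Suppose first that $I'=D$. Then $i_3=4$. Abbreviating $[\{1,2,4\}\cup H]$ to $(124)$, and so on, we see that $[I]$ is one of $(124)$, $(134)$, $(234)$. We take $[J]=(\emptyset)$, $(2)$, $(1)$ respectively, and replace \eqref{cubeid} by
\begin{align*}
(\emptyset)+(124)&=(1)+(24)\,,&(\emptyset)+2\cdot(124)&=(12)+(14)+(24)\,,\\
(2)+(134)&=(12)+(34)\,,&(2)+2\cdot(134)&=(124)+(13)+(34)\,,\\
(1)+(234)&=(12)+(34)\,,&(1)+2\cdot(234)&=(124)+(23)+(34)\,.
\end{align*}
In each line, $J$ and all the sets on the right hand sides are available. In the last two lines we still have $J=\sigma(I)$. In the first line we have $J=H=\sigma(D)$.

Suppose next that $\sigma(I)=D$. Then $i_1=4$. We take $J=\{3\}\cup H$, which is a subset of $\sigma(I)$. Neither $J$ nor $J\cup\{i_1,i_2\}$ contains $1$, so both are available and \eqref{cubeid} applies. Note that $J=\sigma(\{1,2,4\}\cup H)$.

Thus our assignment differs from $\sigma$ only as follows. For each $D\in\cD$, the set $\{1,2,4\}\cup H$ receives the value $\sigma(D)$, which is otherwise unused because $D$ is skipped. The value it gives up is passed to $\sigma^{-1}(D)$, if that set exists. The assignment is therefore injective.
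\end{proof}

\section{Many products from two quadrics}\label{secamp}

\newpara\label{standard} We call a frame \emph{standard} if it has the form
\[
\bigl(\Z^m,\ \{0,\pm\ve_1,\dots,\pm\ve_m\},\ A\bigr)\,,
\]
where $m\ge1$, $\ve_1,\dots,\ve_m$ is the canonical basis, and no element of $A$ is congruent to $0$ or to $\ve_1$. We shall see in \S\,\ref{secobs} that every standard frame carries an obstructed $0$-system. Our task here is to find standard frames of large dimension and small cost.

We say that a standard frame $\fF$ \emph{has $\nu$ products in reserve at cost $\rho$} if every frame obtained from $\fF$ by adjoining finitely many free generators, and then at most $\nu$ products, has cost $\le\rho$. For example, by Lemma\;\ref{elementary} the frame
\begin{equation}\label{start}
\fF_0=(\Z,\ \{0,\pm\ve_1\},\ \emptyset)
\end{equation}
has $\nu$ products in reserve at cost $\nu+1$, for every $\nu$.

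\begin{thm}\label{amplify}
Let $h\ge14$, and let $\fF$ be a standard frame with $40h^2$ products in reserve at cost $\rho$.

Then there is a standard frame $\fF'$ with $2^h-1$ products in reserve at cost $\rho+2$, such that
\[
\dim\fF\le\dim\fF'\le\dim\fF+2^{4h+7}\,.
\]
\end{thm}
\begin{proof}
Write $\fF=(M,S,A)$. Adjoin $6h+16$ free generators
\[
e_i,\ e'_i,\ f_i\quad(1\le i\le 2h)\,,\qquad p_{\theta,j}\quad\bigl(\theta=(\theta_1,\theta_2)\in\{0,1\}^2,\ 1\le j\le4\bigr)\,,
\]
and call the resulting lattice $M'$. In this proof $\gamma$ and $\delta$ denote subsets of $\{1,\dots,2h\}$. We put $e_\gamma=\sum_{i\in\gamma}e_i$, and define $e'_\gamma$ and $f_\gamma$ in the same way. Let
\[
E=\bigl\{\,e_\gamma+e'_\delta+\theta_1f_\gamma+\theta_2f_\delta\ \big|\ \gamma\ne\delta\,,\ \theta\in\{0,1\}^2\,\bigr\}\subseteq M'\,.
\]
Distinct elements of $E$ are incongruent. Indeed, the congruence class determines $\gamma$ and $\delta$. Since $\gamma\neq\delta$, the nonzero elements among $f_\gamma,f_\delta$ are linearly independent modulo $2$, so the class also determines $\theta_1f_\gamma+\theta_2f_\delta$.

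\medskip

\emph{Step 1. We adjoin the elements of $E$, keeping the cost $\le\rho$.}

Split $E$ into four disjoint subsets $E_\theta$, so that each element of $E_\theta$ has an expression as above with the given $\theta$. For each $\theta$, consider the cube \eqref{cubesetup} of dimension $d=4h+4$ in which
\[
b_0=-p_{\theta,1}-p_{\theta,2}-p_{\theta,3}\,,\qquad b_j=p_{\theta,j}\quad(1\le j\le4)\,,
\]
and $b_5,\dots,b_d$ are the elements $e_i+\theta_1f_i$ and $e'_i+\theta_2f_i$. The vertices indexed by sets satisfying \eqref{pattern} are the elements $e_\gamma+e'_\delta+\theta_1f_\gamma+\theta_2f_\delta$ with $\gamma,\delta$ arbitrary. Let $\cD_\theta$ index those among them which are not in $E_\theta$. Every vertex not indexed by $\cD_\theta$ either lies in $E_\theta$ or has an odd coordinate at some $p_{\theta,j}$. Moreover, all vertices have coordinate $0$ at the generators $p_{\theta',j}$ with $\theta'\ne\theta$. Hence the vertices retained in the four cubes are incongruent to each other and to all elements of $M$.

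Now adjoin, as products, the negatives of the $6h+16$ new generators, the $4h$ elements $e_i+f_i$ and $e'_i+f_i$, and the vertices $[I]$ with $|I|\le2$ of the four cubes. Each cube takes $2+d+\binom d2$ products, so the total number is
\[
10h+16+4\left(2+\binom{4h+5}{2}\right)=32h^2+82h+64\le 40h^2\,.
\]
By hypothesis the resulting frame has cost $\le\rho$. We then apply Prop.\;\ref{cube} to the four cubes in turn. This gives a frame $(M',S_1,A_1)$ of cost $\le\rho$ with $E\subseteq S_1$, such that
\begin{equation}\label{used}
\text{each element of $A_1\setminus A$ lies in $E$ or has an odd $p$-coordinate.}
\end{equation}

\medskip

\emph{Step 2. The first quadric.}

Let $\Gamma_1$ be the set of nonempty subsets of $\{1,\dots,h\}$, and $\Gamma_2$ the set of nonempty subsets of $\{h+1,\dots,2h\}$. Adjoin a free generator $u_\gamma$ for each $\gamma\in\Gamma_1\cup\Gamma_2$, and put $u_\gamma=0$ for all other nonempty $\gamma$. For every nonempty $\gamma$, let $w_\gamma$ be a variable and set
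\[
t_\gamma=u_\gamma+f_\gamma\,,\qquad R_\gamma=w_\gamma-z^{t_\gamma}\,.
\]
With all sums running over nonempty subsets, we have
\[
\sum_\gamma z^{e_\gamma+e'_\gamma}R_\gamma^2
=\Bigl(\sum_\gamma z^{e_\gamma}R_\gamma\Bigr)\Bigl(\sum_\delta z^{e'_\delta}R_\delta\Bigr)
-\sum_{\gamma\ne\delta}z^{e_\gamma+e'_\delta}R_\gamma R_\delta\,.
\]
This is an identity of the form \eqref{identity}. Indeed,
\[
z^{e_\gamma}R_\gamma=z^{e_\gamma}w_\gamma-z^{e_\gamma+f_\gamma}z^{u_\gamma}
\]
lies in $\Lambda_2$ because $e_\gamma$ and $e_\gamma+f_\gamma$ belong to $E$, and similarly for $z^{e'_\delta}R_\delta$. For $\gamma\ne\delta$, each of the four terms of $z^{e_\gamma+e'_\delta}R_\gamma R_\delta$ is, up to sign, the product of a character with exponent in $E$, one of $w_\gamma,z^{u_\gamma}$, and one of $w_\delta,z^{u_\delta}$. So it lies in $\Lambda_3$.

The elements $e_\gamma+e'_\gamma$ are pairwise incongruent. They are incongruent to the elements of $A_1$ by \eqref{used}, since the case $\gamma=\delta$ was excluded from $E$. By Prop.\;\ref{squares} we obtain a frame of cost $\le\rho+1$ in which all the $t_\gamma$ have been adjoined.

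\medskip

\emph{Step 3. The second quadric.}

For $(\gamma,\delta)\in\Gamma_1\times\Gamma_2$, the element $f_\gamma+f_\delta$ equals $t_{\gamma\cup\delta}$, so it was adjoined in Step 2. Summing over these pairs, with new variables $w_{\gamma\delta}$, we get
\begin{align*}
\sum_{\gamma,\delta} z^{f_\gamma+f_\delta}\bigl(w_{\gamma\delta}-z^{u_\gamma+u_\delta}\bigr)^2
={}&\sum_{\gamma,\delta}\bigl(z^{t_{\gamma\cup\delta}}w_{\gamma\delta}^2-2z^{t_\gamma}z^{t_\delta}w_{\gamma\delta}\bigr)\\
&+\Bigl(\sum_{\gamma\in\Gamma_1}z^{u_\gamma}z^{t_\gamma}\Bigr)\Bigl(\sum_{\delta\in\Gamma_2}z^{u_\delta}z^{t_\delta}\Bigr)\,.
\end{align*}
This is again of the form \eqref{identity}. The elements $f_\gamma+f_\delta$ are incongruent to each other and to all elements of $M$. They are also incongruent to the elements added to $A$ in Steps 1 and 2, each of which has an odd coordinate at some $e_i$, $e'_i$ or $p_{\theta,j}$. Prop.\;\ref{squares} now gives a frame
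\[
\fG=\Bigl(M'\oplus\bigoplus_{\gamma\in\Gamma_1\cup\Gamma_2}\Z u_\gamma\,,\ S_2\,,\ A'\Bigr)
\]
of cost $\le\rho+2$. Here $A'\subseteq M'$, and $S_2$ contains $u_\gamma$, $u_\delta$ and $u_\gamma+u_\delta$ for all $(\gamma,\delta)\in\Gamma_1\times\Gamma_2$.

\medskip

\emph{Step 4. The new reserve.}

Let $S'\subseteq S_2$ consist of $0$, the basis elements of $M'$ and their negatives, and put $\fF'=(M',S',A')$. No element of $A'\setminus A$ is congruent to an element of $M$, so $\fF'$ is standard. Also
\[
0\le\dim\fF'-\dim\fF\le(6h+16)+4\cdot2^{4h+4}+2\cdot2^{2h}\le2^{4h+7}\,.
\]

Let $\fH$ be obtained from $\fF'$ by adjoining some free generators and then at most $2^h-1$ products. We must show that $\fH$ has cost $\le\rho+2$. Adjoin the same free generators to $\fG$. Using a bijection $\Gamma_1\to\Gamma_2$, group the generators $u_\gamma$ into $2^h-1$ pairs $(u,u')$ with $u,\,u',\,u+u'\in S_2$.

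We go through the products defining $\fH$ in order, using a fresh pair for each of them and applying Lemma\;\ref{elementary}\,(4) twice. To adjoin $s+s'$, substitute $s$ for $u$ and $s'$ for $u'$. Then $u+u'$ becomes $s+s'$. To adjoin $s-s'$, take $u+u',\,u'$ as a basis of $\Z u\oplus\Z u'$, and substitute $s$ for $u+u'$ and $s'$ for $u'$. Then $u$ becomes $s-s'$. These substitutions fix the lattice of $\fH$, which contains $A'$, and they fix the pairs not yet used. At the end we substitute $0$ for the remaining $u_\gamma$ and apply Lemma\;\ref{elementary}\,(1). We arrive at $\fH$ without increasing the cost.
\end{proof}

To reach every dimension, we have to fill the gap between $\dim\fF$ and $\dim\fF'$.

\begin{lemma}\label{fill}
Let $h\ge14$, and let $\fF$ be a standard frame with $40h^2$ products in reserve at cost $\rho$. Then for every integer $j$ with $0\le j\le2^{4h+7}$ there is a standard frame of dimension $\dim\fF+j$ and cost $\le\rho$.
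\end{lemma}
\begin{proof}
If $j\le40h^2$, adjoin $j$ free generators and their negatives.

Otherwise put $d=4h+8$ and adjoin free generators $b_0,\dots,b_d$. With the notation of \eqref{cubesetup}, adjoin their negatives and the vertices $[I]$ with $1\le|I|\le2$. This takes $\binom{d+2}{2}\le40h^2$ products. All vertices of the cube have an odd coordinate at $b_0$, so Prop.\;\ref{cube} applies with $\cD=\emptyset$. It provides
\[
2^d-1-\binom{d+1}{2}\ge 2^{d-1}=2^{4h+7}
\]
successive applications of Cor.\;\ref{onesquare}, each of which raises the dimension by $1$. We stop after $j-d-1$ of them, and use Lemma\;\ref{elementary}\,(1) to return to a standard frame.
\end{proof}

\begin{coro}\label{alldim}
For every $n\ge1$ there is a standard frame of dimension $n$ and cost $\le2\log^*n+7841$.
\end{coro}
\begin{proof}
Define even integers $h_i$ by $h_0=14$ and $h_{i+1}=2^{h_i/2-3}$. Then
\[
40h_{i+1}^2=\tfrac58\cdot2^{h_i}\le2^{h_i}-1\,.
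\]
Moreover $h_i\ge2\,\tow(i)+12$. This holds for $i=0$, and if it holds for $i$, then
\[
h_{i+1}\ge8\,\tow(i+1)\ge2\,\tow(i+1)+12\,.
\]

The frame $\fF_0$ of \eqref{start} has dimension $1$, and it has $40h_0^2=7840$ products in reserve at cost $7841$. By Thm.\;\ref{amplify} we obtain standard frames $\fF_i$ with $40h_i^2$ products in reserve at cost $7841+2i$, such that $\dim\fF_{i+1}$ lies in the interval
\[
\bigl[\,\dim\fF_i\,,\ \dim\fF_i+2^{4h_i+7}\,\bigr]\,.
\]
The intervals with $i\le\log^*n$ therefore cover all integers from $1$ to $\tow(\log^*n)$. One of them contains $n$, and Lemma\;\ref{fill} gives the result.
\end{proof}

\section{A nontrivial zero-cycle for standard frames}\label{secobs}

It remains to produce an obstructed system on each standard frame. We work with Milnor $K$-theory modulo $2$ and with curves only, so the argument is the same in all characteristics.

\medskip

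The following fact is well known (cf. \cite{EL72}, and the universal relations in \cite{Sch21}). We include a proof, since we need it in characteristic $2$ as well.

\begin{lemma}\label{pfister}
Let $F$ be a field in which $-1$ is a square. Let $z_1,\dots,z_m\in F^*$, and assume that $\alpha=\{z_1,\dots,z_m\}$ is nonzero in $K^M_m(F)/2$. Let
\[
\varphi=\sum_{a\in\{0,1\}^m}z^ay_a^2\,,
\]
where the $y_a\in F$ are not all zero. Then $\varphi\ne0$, and $\alpha\cdot\{\varphi\}=0$ in $K^M_{m+1}(F)/2$.
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being clear. The class $\alpha'=\{z_1,\dots,z_{m-1}\}$ is nonzero. Write $\varphi=\varphi_0+z_m\varphi_1$, where $\varphi_0,\varphi_1$ are sums of the same kind for $z_1,\dots,z_{m-1}$. If all the $y_a$ occurring in one of these two sums vanish, the result follows from the induction hypothesis and the relation $\{z_m,z_m\}=\{z_m,-1\}=0$.

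Otherwise $\varphi_0,\varphi_1\ne0$ and $\alpha'\cdot\{\varphi_0\}=\alpha'\cdot\{\varphi_1\}=0$. Put $\xi=z_m\varphi_1/\varphi_0$. Then $\alpha=\alpha'\cdot\{-\xi\}$, so $\xi\ne-1$. Hence $\varphi=\varphi_0(1+\xi)\neq0$, and
$\alpha\cdot\{\varphi\}=\alpha'\cdot\{-\xi,\,1+\xi\}=0$.
\end{proof}

\newpara\label{reference} Fix a standard frame $\fF=(\Z^m,S,A)$ and write $z_i=z^{\ve_i}$. Let $k=\ov{k_0((\tau))}$, where $k_0$ is the prime field. Let $V$ be the affine $k$-scheme, with coordinates $z_i^{\pm1}$, $y_a$ and $x$, defined by
\begin{equation}\label{refeq}
\sum_{a\in A}z^ay_a^2+z_1(x^2+x)+\tau G^2=0\,,\qquad G=\sum_{i=1}^m\bigl(z_i+z_i^{-1}\bigr)\,.
\end{equation}
Since $G\in\Lambda_1(S,x)$, this is a $0$-system on $\fF$. Its expected dimension is $\dim\fF$.

\medskip

The term $\tau G^2$ controls the behavior of $V$ at infinity. Squares are used for this purpose in \cite{Sch19}, and an estimate similar to the one below occurs in \cite[\S\,3]{BBPZ26}.

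\begin{lemma}\label{boundary}
Let $L/k$ be a field extension, $C\subseteq V_L$ an integral closed curve and $\phi\in L(C)^*$. Let $v$ be a normalized discrete valuation of $L(C)$, trivial on $L$, with residue field $\kappa(v)$. If
\[
\partial_v\{\phi,z_1,\dots,z_m\}\ne0\quad\text{in }\ K^M_m(\kappa(v))/2\,,
\]
then $v$ has a center on $C$.
\end{lemma}
\begin{proof}
Fix a uniformizer $\pi$ and an indeterminate $T$. For $\psi=u\pi^j$ with $u$ a unit, put $\mathrm{in}(\psi)=\bar uT^j\in\kappa(v)(T)$. The map $\mathrm{in}$ is multiplicative, and the formula for the residue map shows that
\[
\partial_v\{\phi,z_1,\dots,z_m\}=\partial_{T=0}\{\mathrm{in}(\phi),\mathrm{in}(z_1),\dots,\mathrm{in}(z_m)\}\,.
\]
Thus $\{\mathrm{in}(z_1),\dots,\mathrm{in}(z_m)\}$ is nonzero modulo $2$. It follows that
\begin{equation}\label{nocancel}
v\Bigl(\sum_{a\in B}z^a\psi_a^2\Bigr)=\min_{a\in B}v(z^a\psi_a^2)
\end{equation}
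for every set $B\subseteq\Z^m$ of pairwise incongruent elements and all $\psi_a\in L(C)$. Indeed, if \eqref{nocancel} failed, then the initial terms of the summands of least valuation would add up to zero, contrary to Lemma\;\ref{pfister}.

As $\fF$ is standard and $\tau$ is a square in $k$, we may apply \eqref{nocancel} to \eqref{refeq}, with $B=A\cup\{\ve_1,0\}$. With the convention $v(0)=\infty$, this gives
\begin{equation}\label{minimum}
v(z_1x)=\min\bigl\{\,v(z^ay_a^2)\ \ (a\in A)\,,\ \ v(z_1x^2)\,,\ \ 2v(G)\,\bigr\}\,.
\end{equation}
In particular $v(z_1x)\le v(z_1x^2)$, so $v(x)\ge0$.

Let $\mu=\max_i|v(z_i)|$ and suppose that $\mu>0$. For each $i$, at most one of $z_i,z_i^{-1}$ has negative valuation. So the monomials of $G$ with negative valuation have incongruent exponents, and \eqref{nocancel} yields $v(G)=-\mu$. Then \eqref{minimum} gives $-2\mu\ge v(z_1x)\ge-\mu$, which is absurd. Hence all the $z_i$ are units at $v$, and \eqref{minimum} shows that $v(y_a)\ge0$ for all $a\in A$. The coordinate ring of $C$ is therefore contained in the valuation ring of $v$.
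\end{proof}

\begin{prop}\label{obstruction}
The system $\eqref{refeq}$ is obstructed.
\end{prop}
\begin{proof}
Let $L/k$ be a field extension. In analogy with Merkurjev's pairing \cite{Mer08}, we attach to a closed point $P\in V_L$ the class
\[
\Phi(P)=N_{L(P)/L}\{z_1(P),\dots,z_m(P)\}\in K^M_m(L)/2\,,
\]
and extend $\Phi$ additively to zero-cycles. We first show that $\Phi$ factors through $\CH_0(V_L)/2$.

Let $C\subseteq V_L$ be an integral closed curve and $\phi\in L(C)^*$. The reciprocity law for Milnor $K$-theory on the regular projective model of $C$ (\cite[Prop.\;2.2]{Ros96}) states that
\[
\sum_vN_{\kappa(v)/L}\,\partial_v\{\phi,z_1,\dots,z_m\}=0\,,
\]
where $v$ runs over the normalized discrete valuations of $L(C)$ that are trivial on $L$. By Lemma\;\ref{boundary}, only those with a center on $C$ contribute modulo $2$. If $v$ has center $P$, then the $z_i$ are units at $v$, and the contribution of $v$ is $v(\phi)\,[\kappa(v):L(P)]\,\Phi(P)$. The sum of the integers $v(\phi)\,[\kappa(v):L(P)]$ over all $v$ with center $P$ is the multiplicity of $P$ in $\mathrm{div}_C(\phi)$ (\cite[Example\;1.2.3]{Ful98}). So $\Phi(\mathrm{div}_C(\phi))=0$, as required.

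We now construct a nonsingular point on which $\Phi$ does not vanish. Let $v_0$ be the $\tau$-adic valuation of $k$, with value group $\Q$. Extend it to the rational function field $k(z_1,\dots,z_m)$ by
\[
v\Bigl(\sum_a\lambda_az^a\Bigr)=\min_{\lambda_a\ne0}\,\bigl(v_0(\lambda_a),\,a\bigr)\in\Gamma:=\Q\times\Z^m\,,
\]
where $\Gamma$ is ordered lexicographically. Let $L$ be the henselization, whose value group is still $\Gamma$. The first component of $v(\tau G^2/z_1)$ is $1$, so the equation
\[
x^2+x+\tau G^2/z_1=0
\]
has a root $x\in L$ with $v(x)>0$. Together with $y_a=0$ for all $a$, it defines a point $P\in V(L)$. This point is nonsingular, because the derivative of \eqref{refeq} with respect to $x$ is $z_1(2x+1)\ne0$.

Finally, there is a homomorphism
\[
K^M_m(L)/2\longrightarrow{\textstyle\bigwedge^m}(\Gamma/2\Gamma)\cong\Z/2\,;\quad
\{\psi_1,\dots,\psi_m\}\longmapsto v(\psi_1)\wedge\dots\wedge v(\psi_m)\,.
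\]
It is well defined since, for $\psi\neq0,1$, the values $v(\psi)$ and $v(1-\psi)$ are equal or one of them is zero. It sends $\Phi(P)=\{z_1,\dots,z_m\}$ to the generator. Hence $[P]\ne0$ in $\CH_0(V_L)/2$.
\end{proof}

\newpara\label{end} We can now prove the theorems of the introduction.

\begin{proof}[Proof of Theorem\;\ref{affine}]
By Cor.\;\ref{alldim} there is a standard frame of dimension $n$ and cost $\le r$. By Prop.\;\ref{obstruction} it carries an obstructed $0$-system of expected dimension $n$. So there is an obstructed $r$-system of expected dimension $n$ on the trivial frame. Since this system has a nonsingular point, its linear equations have independent differentials, and they define an affine subspace of dimension $n+r+1$. Restricting the other equations to this subspace gives the scheme $V$.
\end{proof}

\begin{proof}[Proof of Theorem\;\ref{main}]
Order the degrees so that $d_c\ge3$. Theorem\;\ref{affine}, with $r=c-1$, gives an obstructed system $F_1,\dots,F_c$ on $\bA^{n+c}$ with $\deg F_i\le d_i$. Now apply Prop.\;\ref{transfer}. Assertions (1) and (2) follow from the properties of the torsion order recalled in the introduction.
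\end{proof}

\begin{thebibliography}{BBPZ26}

\bibitem[BBPZ26]{BBPZ26}
C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang.
Stable irrationality of quartic hypersurfaces.
Preprint, arXiv:2611.15702, 2026.

\bibitem[CL17]{CL17}
A.~Chatzistamatiou and M.~Levine.
Torsion orders of complete intersections.
\emph{Algebra Number Theory}, 11:1779--1835, 2017.

\bibitem[CTO89]{CTO89}
J.-L.~Colliot-Th\'el\`ene and M.~Ojanguren.
Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford.
\emph{Invent. Math.}, 97:141--158, 1989.

\bibitem[CTP16]{CTP16}
J.-L.~Colliot-Th\'el\`ene and A.~Pirutka.
Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 49:371--397, 2016.

\bibitem[EL72]{EL72}
R.~Elman and T.~Y.~Lam.
Pfister forms and $K$-theory of fields.
\emph{J. Algebra}, 23:181--213, 1972.

\bibitem[Ful98]{Ful98}
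W.~Fulton.
\emph{Intersection Theory}. Second edition, Springer, Berlin, 1998.

\bibitem[Hot26]{Hot26}
J.~Hotchkiss.
The rationality problem for hypersurfaces of degree at least five.
Preprint, arXiv:2610.10509, 2026.

\bibitem[LS25]{LS25}
J.~Lange and S.~Schreieder.
On the rationality problem for low degree hypersurfaces.
\emph{Forum Math. Pi}, 13:e25, 2025.

\bibitem[LX26]{LX26}
J.~Liang and S.~Xu.
Decompositions of the diagonal of complete intersections in products of projective spaces.
Preprint, arXiv:2611.18966, 2026.

\bibitem[LZ25]{LZ25}
J.~Lange and G.~Zhang.
Torsion order and irrationality of complete intersections.
Preprint, arXiv:2510.24258, 2025.

\bibitem[Mer08]{Mer08}
A.~Merkurjev.
Unramified elements in cycle modules.
\emph{J. Lond. Math. Soc. (2)}, 78:51--64, 2008.

\bibitem[NO22]{NO22}
J.~Nicaise and J.~C.~Ottem.
Tropical degenerations and stable rationality.
\emph{Duke Math. J.}, 171:3023--3075, 2022.

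\bibitem[Ros96]{Ros96}
M.~Rost.
Chow groups with coefficients.
\emph{Doc. Math.}, 1:319--393, 1996.

\bibitem[Sch19]{Sch19}
S.~Schreieder.
Stably irrational hypersurfaces of small slopes.
\emph{J. Amer. Math. Soc.}, 32:1171--1199, 2019.

\bibitem[Sch21]{Sch21}
S.~Schreieder.
Torsion orders of Fano hypersurfaces.
\emph{Algebra Number Theory}, 15:241--270, 2021.

\bibitem[Voi15]{Voi15}
C.~Voisin.
Unirational threefolds with no universal codimension $2$ cycle.
\emph{Invent. Math.}, 201:207--237, 2015.

\end{thebibliography}

\end{document}
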